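\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{observation}{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\fr}{\mathfrak}
\newcommand{\g}{\fr g}
\newcommand{\p}{\fr p}
\newcommand{\so}{\fr{so}}
\newcommand{\Ein}{\mathbf{Ein}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

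\title[Conformal actions of higher-rank lattices]{An embedding theorem for conformal actions of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group $G$ of real-rank at least $2$. We prove that $\Gamma$ has an unbounded conformal action on some compact pseudo-Riemannian manifold of signature $(p,q)$ if and only if $\g$ embeds into $\so(p+1,q+1)$. No invariant measure is assumed, and $\Gamma$ need not be uniform. This determines the optimal index of every such lattice. For many groups, including $\SU(r,k)$, $\Sp(r,k)$ and the split forms of $F_4$ and $E_8$, we also prove that the metric is conformally flat when its index is optimal. The same method gives sharp embedding theorems for affine and projective actions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

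A pseudo-Riemannian conformal structure of signature $(p,q)$, $p+q\geq 3$, is infinitesimally modeled on the Einstein Universe $\Ein^{p,q}$, whose conformal group is $\mathrm{PO}(p+1,q+1)$. In the spirit of the programs of Zimmer and Gromov, one expects a simple Lie group, or one of its lattices, to act on a compact conformal manifold only if it already acts on the model. This article proves it for lattices of higher rank.

For isometric actions, the corresponding statement is due to Zimmer \cite{Zi1}: if a lattice in a higher-rank simple group $G$ has an unbounded isometric action in signature $(p,q)$, then $\g$ embeds into $\so(p,q)$. The proof uses the invariant volume, whereas a conformal action may preserve no measure. For connected groups acting conformally, the real-rank is at most $\min(p,q)+1$ \cite{Zi2}, and the case of equality is understood \cite{BN,FZ,BFM}. For groups of rank $1$, Pecastaing \cite{Pe1} found the smallest possible index $\min(p,q)$, and proved conformal flatness in this index for the non-exceptional groups.

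He then asked for the \emph{optimal index} $k_\Gamma$ of a higher-rank lattice $\Gamma$, the smallest index of a compact manifold on which $\Gamma$ has an unbounded conformal action \cite[Definition 1.3]{Pe2}. Using the methods of \cite{BFH,BRW2}, he extended the rank bound and its equality case to uniform lattices \cite{Pe2,Pe3}. For restricted root systems $F_4,E_6,E_7,E_8$, he obtained $k_\Gamma\geq 7,8,14,28$ respectively, and suspected that these bounds are not sharp. For classical groups, these works give no lower bound beyond the real-rank.

\subsection{Main results}

Throughout, $G$ is the group of real points of a simply connected, almost $\R$-simple algebraic group of real-rank at least $2$, and $\Gamma<G$ is any lattice. An action by automorphisms of a geometric structure is \emph{unbounded} if its image is not relatively compact in the automorphism group.

\begin{theorem}\label{thm:embedding}
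Let $p+q\geq 3$. The lattice $\Gamma$ has an unbounded conformal action on some compact pseudo-Riemannian manifold of signature $(p,q)$ if and only if $\g$ embeds into $\so(p+1,q+1)$.
\end{theorem}

The condition is sufficient because $G$ then acts on $\Ein^{p,q}$. Thus $k_\Gamma+1$ is the smallest index of a non-trivial orthogonal representation of $\g$. Here are some values, where $2\leq r\leq k$, the group $\SU(2,2)$ is counted as $\SO(2,4)$, and the exceptional groups are split.
\[
\begin{array}{|c|c|c|c|c|c|c|c|c|}\hline
G&\SO(r,k)&\SU(r,k)&\Sp(r,k)&G_2&F_4&E_6&E_7&E_8\\\hline
k_\Gamma&r-1&2r-1&4r-1&2&11&26&55&119\\\hline
\end{array}
\]

Our second result concerns the geometry in the limit case.

\begin{theorem}\label{thm:flat}
Let $(M,g)$ be a compact pseudo-Riemannian manifold of signature $(p,q)$, with $p\leq q$ and $p+q\geq3$, on which $\Gamma$ has an unbounded conformal action. If $\g$ embeds neither into $\so(p,q)$ nor into $\fr{sl}(p+1,\R)$, then $(M,g)$ is conformally flat.
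\end{theorem}

In particular, $(M,g)$ is conformally flat when $p=k_\Gamma$ and $G$ is any group of the table other than $E_6$ and $E_7$.

\begin{remark}
The second hypothesis excludes the groups whose optimal representation has the form $U\oplus U^*$. We do not prove flatness for them. For uniform lattices of $\mathrm{SL}(p+1,\R)$ the rank is $p$, so this case is not covered by \cite{Pe2} either.
\end{remark}

\subsection{Affine and projective structures}

The dynamical part of the proof applies to general Cartan geometries, and it also gives the following.

\begin{theorem}\label{thm:affine}
Let $d\geq2$. The lattice $\Gamma$ has an unbounded action on some compact $d$-manifold preserving an affine connection if and only if $\g$ embeds into $\fr{sl}(d,\R)$. It has one preserving a projective class of connections if and only if $\g$ embeds into $\fr{sl}(d+1,\R)$.
\end{theorem}

Here sufficiency is shown by the Hopf manifold $(\R^d\setminus\{0\})/\langle 2\,\mathrm{id}\rangle$ and by $\R P^d$.

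\subsection{Relations with CR geometry}

An integrable CR structure of hypersurface type, with non-degenerate Levi form of signature $(p,q)$, induces a conformal structure of signature $(2p+1,2q+1)$ on its canonical circle bundle (see \cite{Lee}). The construction is natural, and one structure is flat exactly when the other is. As in \cite{Pe1}, we deduce:

\begin{corollary}
If a lattice in $\Sp(r,k)$, $2\leq r\leq k$, has an unbounded action on a compact CR manifold as above, then $\min(p,q)\geq 2r-1$. If equality holds, the CR structure is flat.
\end{corollary}

The bound is sharp since $\Sp(r,k)<\SU(2r,2k)$.

\subsection{Organization of the article}

A lattice action provides no vector fields, and the main task is to produce a substitute for them. Following \cite{BRW2}, we take a measure on the suspension that is invariant under the Iwasawa subgroup $AN$. Section \ref{s:background} shows that its conditional measures along stable leaves are carried by nilpotent groups of formal Killing fields.

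In Section \ref{s:leafwise}, we apply the high entropy method of Einsiedler and Katok \cite{EK} to these groups. The outcome is a Lie algebra of formal Killing fields that surjects onto $\g$, which plays the role of Gromov's centralizer theorem \cite{Gr}. The method needs a product structure for leafwise measures. The proofs of \cite{EK,Li} use elements acting isometrically on leaves, which we do not have, so we derive it from the entropy formulas of \cite{BRW1}. For related arguments in smooth dynamics, see \cite{KR,BL}, and \cite{RW} for analytic volume-preserving lattice actions.

The bracket of formal Killing fields differs from that of the model by a curvature term. Section \ref{s:embedding} removes this term and proves Theorems \ref{thm:embedding} and \ref{thm:affine}. Section \ref{s:flat} proves Theorem \ref{thm:flat}.

\subsection*{Conventions and notations}

Manifolds are connected, without boundary, and $C^\infty$. We fix $\fr a$ and $\fr n$ as in an Iwasawa decomposition of $\g$, with groups $A$ and $N$. Roots and weights are restricted ones, and $E_w$ is the weight space of $w\in\fr a^*$ in an $\fr a$-module $E$. A subspace is \emph{graded} if it is the sum of its weight spaces.

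\section{Background and general observations}\label{s:background}

\subsection{Cartan geometries}

Let $M$ be compact, with a Cartan geometry of type $(\fr l,P)$, where $P<\mathrm{GL}(\fr l)$ is real algebraic with Lie algebra $\p\subset\fr l$. This is a $P$-principal bundle $B\to M$ with an equivariant parallelism $TB\simeq B\times\fr l$ extending that of the fibers. In the conformal, projective and affine cases, $\fr l$ is $\so(p+1,q+1)$, $\fr{sl}(d+1,\R)$ and $\fr{aff}(d,\R)$. We write $\mathbf V$ for its standard module, $\R^{p+1,q+1}$ or $\R^{d+1}$. The automorphism group acts freely and properly on $B$. We assume given an unbounded action of $\Gamma$ by automorphisms.

\begin{observation}\label{obs:measure}
If $\Gamma$ preserves a probability measure on $M$, then $\g$ embeds into $\p$.
\end{observation}

\begin{proof}
This is Zimmer's argument. We may assume that the measure is ergodic. By cocycle superrigidity \cite[Theorem 1.4]{FM}, the cocycle $\Gamma\times M\to P$ of the action on $B$ is cohomologous to the product of a continuous homomorphism $G\to P$ and a cocycle with values in a compact group. If the homomorphism were trivial, $\Gamma$ would preserve a probability measure on $B$. By properness, the action would be bounded.
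\end{proof}

Let $Y=\Gamma\backslash(G\times B)$, on which $G\times P$ acts on the right, and $X=Y/P=\Gamma\backslash(G\times M)$. We write $y\mapsto\bar y$ for the projection. Put $\fr e=\g\oplus\fr l$, with projection $\pi:\fr e\to\g$. Every $\xi\in\fr e$ defines a vector field $\hat\xi$ on $Y$, whose time-one map we write $y\mapsto\exp_y\xi$. Define $K:Y\to\Lambda^2\fr e^*\otimes\fr e$ by $[\hat\xi,\hat\zeta]=\widehat{K(\xi,\zeta)}$. Then $K=[\,,]-\kappa$, where the curvature $\kappa:Y\to\Lambda^2\fr l^*\otimes\fr l$ vanishes as soon as one argument is in $\p$. Let
\[
J_r(y)(\xi_1,\dots,\xi_r)=(\hat\xi_1\cdots\hat\xi_rK)(y),\qquad J(y)=(J_r(y))_{r\geq0},\qquad (D_\xi J)_r=J_{r+1}(\xi,\cdot).
\]
The map $J$ is $G$-invariant and $P$-equivariant. The space $\{\xi\in\fr e: D_\xi J(y)=0\}$ is closed under $K(y)$, and the Jacobi identity for vector fields shows that it is a Lie algebra. It is the direct sum of $\g$ and of a subspace of $\fr l$, the algebra of \emph{formal Killing fields} at $y$.

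\subsection{Lyapunov frames}

Let $M'\subset M$ be non-empty, compact and $\Gamma$-invariant. By amenability, $\Gamma\backslash(G\times M')$ carries an $AN$-invariant probability measure $\mu$ projecting to the Haar measure of $\Gamma\backslash G$. We take it $AN$-ergodic. It is then $A$-ergodic by Mautner's lemma. If $\mu$ is $G$-invariant, Observation \ref{obs:measure} applies.

For $\phi\in P$, let $\ell(\phi)=\log\max(\|\phi\|,\|\phi^{-1}\|)$. Fix a compact set $B_0\subset B$ projecting onto $M$. Let $|y|$ be the infimum of $d_G(e,s)+\ell(\phi)$ over all expressions $y=[s,b\phi]$ with $b\in B_0$. The word metric of $\Gamma$ is comparable with $d_G$ \cite{LMR}, so
\begin{equation}\label{eq:size}
\ell(\phi)=O(1+|y|+|y\phi|).
\end{equation}
For the same reason, the cocycle of $A$ on $Y\to X$ has finite logarithmic moments of all orders, and Pesin theory applies on $X$ even if $\Gamma$ is not uniform \cite[Section 2]{BRW2}.

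\begin{lemma}\label{lem:frames}
There are a homomorphism $\lambda:\fr a\to\p$ with $\R$-split image, a value $J$ of the map $J(\cdot)$, and a measurable $A$-invariant reduction $Y_0\subset Y$ to the stabilizer $Z<P$ of $(\lambda,J)$, with the following properties. We have $J(y)=J$ on $Y_0$. For $a\in\fr a$ and $\tilde a=(e^a,e^{\lambda(a)})$, we have $|y\tilde a^n|=o(|n|)$ for $y\in Y_0$ above almost every point.
\end{lemma}

\begin{proof}
The Oseledets splitting of $Y\times_P\fr l$ \cite[Theorem 2.4]{BRW1}, read in the frame $y$, defines $\lambda_y:\fr a\to\fr{gl}(\fr l)$, which acts on each summand by the opposite of the Lyapunov functional. By Chevalley's theorem, $P$ is the stabilizer of a line in a tensor representation. The associated invariant line bundle lies in an Oseledets summand, so $\lambda_y(\fr a)\subset\p$. The estimate on $|y\tilde a^n|$ restates the control of norms and angles in Oseledets' theorem.

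Orbits of algebraic actions are locally closed. Hence, by ergodicity, $(\lambda_y,J_0(y),\dots,J_r(y))$ lies almost surely in a single $P$-orbit, for every $r$. The stabilizers form a decreasing sequence of algebraic groups, which is eventually constant. So $(\lambda_y,J(y))$ lies in a single orbit, and we let $Y_0$ be the preimage of one of its points.
\end{proof}

We grade $\fr e$ by $a\mapsto\ad(a,\lambda(a))$. ``Almost every $y$'' will mean every $y\in Y_0$ above a conull subset of $X$. Our statements are $Z$-equivariant, so they can be checked along a fixed measurable section of $Y_0$. Lusin's theorem, Poincar\'e recurrence and \eqref{eq:size} give:

\begin{observation}\label{obs:rec}
Fix $a\in\fr a$ and countably many measurable functions on $Y_0$. For almost every $y$ in the section, there are $h_j=(e^{n_ja},z_j)\in A\times Z$, with $n_j\to+\infty$, such that $yh_j\to y$, the values of the functions at $yh_j$ tend to their values at $y$, and $\ell(e^{-n_j\lambda(a)}z_j)=o(n_j)$. In particular, $\Ad(h_j^{-1})$ contracts $\fr e_w$ exponentially when $w(a)>0$.
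\end{observation}

Since $z_j$ fixes $J$, it follows that $J$ has weight zero. Thus $\fr k=\{\xi:D_\xi J=0\}$ is a graded Lie algebra containing $\g$ and the graph of $\lambda$, and $A\times Z$ acts on it by automorphisms.

\subsection{Stable leaves}

We call \emph{cone} the set of non-zero weights of $\fr e$ lying in a closed convex cone that contains no line. A \emph{ray} is a cone contained in a half-line. For a cone $C$ and a graded space $E$, let $E^C=\bigoplus_{w\in C}E_w$. Let $T^C$ be the simply connected nilpotent group with Lie algebra $\fr k^C$. Intersecting the stable foliations of the $e^a$, for $a$ positive on $C$, gives a measurable foliation $W^C$ of $X$ tangent to $\fr e^C/\p^C$ \cite[Section 4]{BRW1}.

\begin{lemma}\label{lem:leaves}
There is a conull set $X_1\subset X$ such that, for every cone $C$ and every $y\in Y_0$ above $X_1$:
\begin{enumerate}
\item The map $\exp\xi\mapsto\exp_y\xi$, written $t\mapsto yt$, is defined on $T^C$ and pulls back the parallelism to the Maurer--Cartan form. The resulting action of $T^C\rtimes Z$ on $yT^CZ$ is free.
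\item The set $yT^C$ projects into $W^C(\bar y)$. For every $x'\in X_1\cap W^C(\bar y)$, there is a unique $t\in T^C$ such that $yt$ is in $Y_0$ and projects to $x'$.
\item If $x'=\bar yu$ with $u\in\exp\g^C$, then $t=(u,e^v)$ with $v\in\p\cap\fr k^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $a$ positive on $C$ and $h_j$ as in Observation \ref{obs:rec}. For $\xi\in\fr e^C$, the point $\exp_y\xi=\exp_{yh_j}(\Ad(h_j^{-1})\xi)h_j^{-1}$ is defined. Write Taylor's formula for $J_r$ at $yh_j$ and transport it back by $h_j^{-1}$. If the order is large enough, the remainder tends to $0$. Hence
\begin{equation}\label{eq:jets}
J(\exp_y\xi)=e^{D_\xi}J .
\end{equation}
The series is finite in each component, and its terms other than $J$ have weights that are sums of elements of $C$. So $K(\fr e^C,\fr e^C)\subset\fr e^C$ along $\exp_y\fr e^C$. The pull-back of the parallelism by $\exp_y$ satisfies, along rays, a linear differential equation with coefficients given by $K$. It follows that $\exp_y\fr e^C$ is an integral manifold of the distribution $\fr e^C$. On $\exp_y\fr k^C$ the function $K$ is constant, and the same equation gives the Maurer--Cartan form.

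Suppose that $yt=yz$ with $z\in Z$, and apply $h_j$. As $h_j^{-1}th_j$ is exponentially close to $e$, so is $z_j^{-1}zz_j$. Since $z$ centralizes $\lambda(\fr a)$, Observation \ref{obs:rec} forces $z=e$, and then $t=e$. This proves (1).

By Lemma \ref{lem:frames}, $\exp_y\fr e^C$ projects into $W^C(\bar y)$. The projection covers a neighborhood of $\bar y$ in the leaf, hence the whole leaf by recurrence. Let $y'=\exp_y\xi$ lie above $x'\in X_1$, and let $\phi\in P$ satisfy $y'\phi\in Y_0$. Both $|y'\tilde a^{n_j}|$ and $|y'\phi\tilde a^{n_j}|$ are $o(n_j)$. By \eqref{eq:size}, $e^{-n\lambda(a)}\phi e^{n\lambda(a)}$ does not grow exponentially, so it is bounded for $n\geq0$. This holds for a dense set of $a$ positive on $C$. Therefore $\phi=e^vz$, where $v\in\p^C$ and $z$ centralizes $\lambda(\fr a)$.

Now $y'e^v=\exp_y\xi'$ for some $\xi'\in\fr e^C$: after applying $h_j$, this is the local integrability seen above. Since $J(y'e^v)=z\cdot J$ has weight zero, \eqref{eq:jets} gives $e^{D_{\xi'}}J=J=z\cdot J$. Thus $\xi'\in\fr k^C$ and $z\in Z$, which proves (2). For (3), take $y'=yu$ and $\xi'=\log u+v$.
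\end{proof}

\section{Formal Killing fields from leafwise measures}\label{s:leafwise}

By Lemma \ref{lem:leaves}, the leafwise measure of $\mu$ on $W^C(\bar y)$ lifts to a Radon measure $\sigma_y^C$ on $T^C$, defined up to a scalar. After reducing $X_1$, the usual properties of leafwise measures read as follows.
\begin{itemize}
\item[(a)] We have $e\in\supp\sigma^C_y$, and $\sigma^C_{yt}\propto t^{-1}\sigma_y^C$ whenever $yt\in Y_0$ is above $X_1$.
\item[(b)] For $h\in A\times Z$, almost surely, $\sigma_{yh}^C\propto h^{-1}\sigma_y^Ch$.
\item[(c)] For $C'\subset C$, the conditional measure of $\sigma_y^C$ on $tT^{C'}$ is almost surely $t\sigma_{yt}^{C'}$.
\end{itemize}

\subsection{Entropy}

Let $a$ be positive on $C$, with $w(a)\neq0$ for all weights $w\neq0$, and let $f:X\to X$ be the translation by $e^{-a}$. We choose $a$ such that $f$ is ergodic \cite{PS}. There is a measurable partition $\eta^C$, refined by $f^{-1}\eta^C$, whose atom at almost every $x$ is a relatively compact neighborhood of $x$ in $W^C(x)$ \cite{LY,BRW1}. The entropy $h^C=H(f^{-1}\eta^C|\eta^C)$ is finite. Let $\mathcal F$ be the partition into fibers of $X\to\Gamma\backslash G$. We will use the following formulas.

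\begin{theorem*}[{\cite[Corollary 13.2 and Theorem 13.6]{BRW1}}]
If $C=\{w:w(a)>0\}$, then $h^C$ is the sum of the $h^\chi$ over the rays $\chi\subset C$. For each of these rays,
\begin{equation}\label{eq:AR}
h^\chi=\Tr(\ad a|_{\g^\chi})+H(f^{-1}\eta^\chi|\eta^\chi\vee\mathcal F).
\end{equation}
\end{theorem*}

\begin{observation}\label{obs:entropy}
Let $F$ be the first return map of $f$ to a set $\cB$ of positive measure. Let $\eta$ be a measurable partition of $\cB$ into subsets of $W^C$-leaves of finite positive leafwise measure. Assume that $F^{-1}\eta$ refines $\eta$ and that the return time is constant on its atoms. Then, for the normalized measure on $\cB$, we have $H(F^{-k}\eta|\eta)=kh^C/\mu(\cB)$.
\end{observation}

\begin{proof}
Let $\psi(x)$ be the logarithm of the ratio of the leafwise measures of $\eta(x)$ and $\eta^C(x)$. If $F^kx=f^nx$, the information functions $I(F^{-k}\eta|\eta)$ and $I(f^{-n}\eta^C|\eta^C)$ differ at $x$ by $\psi(x)-\psi(F^kx)$. Both are Birkhoff sums of non-negative functions. We conclude by the ergodic theorem, letting $k\to\infty$ with $\psi(F^kx)$ bounded.
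\end{proof}

\subsection{Product structure}

We write $*$ for the image of a product measure under multiplication.

\begin{proposition}\label{prop:product}
Let $C_0$ be an extreme ray of a cone $C$, and $C_1=C\setminus C_0$. Then $\sigma_y^C\propto\sigma_y^{C_1}*\sigma_y^{C_0}$ for almost every $y$.
\end{proposition}

\begin{proof}
Write the elements of $T^C=T^{C_1}\rtimes T^{C_0}$ as $t=t_1t_0$, and call \emph{rectangle} a product set in these coordinates. Left translations and the action of $A\times Z$ preserve the class of rectangles. Let $|t_i|=\|\log t_i\|$ and $Q_r=\{|t_0|<r,\ |t_1|<r\}$. We will compute the three entropies with one partition into rectangles.

\smallskip\noindent\emph{Step 1: boxes.}
Fix a small $\varepsilon>0$. Choose a compact set $\Omega\subset Y_0$ above a subset of $X_1$ of positive measure, $r_0>0$ and a large $n_0$, such that for $y\in\Omega$ the set $yQ_{r_0}$ projects into $\eta^C(\bar y)$, and $|y\tilde a^n|\leq\varepsilon n$ for $n\geq n_0$. Shrinking $\Omega$ and $r_0$, we may assume that the projection of $\Omega Q_{r_0}$ is disjoint from its first $n_0$ iterates.

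Select measurably one $y\in\Omega$ above each atom of $\eta^C$ that meets the projection of $\Omega$. We call $yQ_{r_0}Z$ a \emph{box of level $0$}, and its translate by $e^{-na}$ a box of level $n$. A box defines a coordinate $t$ on its $T^C\rtimes Z$-orbit. There is at most one box of level $n$ above each atom of $f^n\eta^C$.

Suppose that a box of level $0$ meets a box of level $n\geq1$. Then $n\geq n_0$ and $yth=y't'$, with $y,y'\in\Omega$, $t,t'\in Q_{r_0}$ and $h=(e^{na},z)$. By \eqref{eq:size}, $\ell(e^{-n\lambda(a)}z)=O(\varepsilon n)$. Hence the change of coordinates $s\mapsto t'h^{-1}t^{-1}sh$ contracts a left-invariant metric by a factor $e^{-cn}\leq1/2$, for a constant $c>0$.

\smallskip\noindent\emph{Step 2: tiles.}
Say that a box is \emph{linked} to a box $R$ of level $0$ if it ends a chain of boxes starting at $R$, with strictly increasing levels, each meeting the next. At most one box of each level $n$ is linked to $R$, because the chain stays above one atom of $f^n\eta^C$. Let $t^{(n)}$ be its coordinate. By Step 1, $t^{(n)}(R)$ lies in a fixed compact set and has diameter $O(e^{-cn})$.

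For $r<r_0$, cut the part $Q_r$ of $R$ according to all the conditions $|t_i^{(n)}|<r$, for $i=0,1$ and all linked boxes. We call the pieces \emph{tiles}. They are rectangles. Since linking is transitive, a tile that meets the translate of another tile by $e^{-na}$, $n\geq0$, is contained in it.

Given a point of $R$, the set of $r$ for which the $n$-th condition cuts $R$ has length $O(e^{-cn})$. By Borel--Cantelli and Fubini, we can fix $r$ such that almost every point of the tiles is interior to its tile for the topology of $T^C$. Let $\cB$ be the set of points of $X_1$ whose frames in $Y_0$ lie in a tile, and let $\eta$ be the induced partition. It satisfies the hypotheses of Observation \ref{obs:entropy}. So do its refinements by the coordinate $t_1$, for $W^{C_0}$, and by the coordinate $t_0$, for $W^{C_1}$.

\smallskip\noindent\emph{Step 3: Jensen's inequality.}
Let $\nu$ be the conditional measure on a tile, and $\nu_1$ the law of $t_1$. The atoms of $F^{-k}\eta$ in this tile are traces of disjoint rectangles $D=D_1D_0$, whose diameters tend to $0$ as $k\to\infty$. For $t\in D$, put
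\[
\Phi(t)=\frac{\nu(D|t_1)\,\nu_1(D_1)}{\nu(D)},\qquad \Psi(t)=\frac{\nu(D|t_0)}{\nu_1(D_1)} .
\]
We have $\int\Phi^{-1}d\nu\leq\sum_D\nu(D)=1$. We also have $\int\Psi^{-1}d\nu\leq1$, because for fixed $t_0$ the sets $D_1$ such that $t_0\in D_0$ are disjoint. So $\log\Phi$ and $\log\Psi$ have non-negative integrals. By Observation \ref{obs:entropy}, the mean of $\log\Phi+\log\Psi$ over $\cB$ is $k(h^C-h^{C_0}-h^{C_1})/\mu(\cB)$. Hence $h^C\geq h^{C_0}+h^{C_1}$.

This inequality holds for every cone on which $a$ is positive. We can pass from $\{w:w(a)>0\}$ to $C$, then to $C_1$, then to $\emptyset$, by removing one extreme ray at a time. The additivity quoted above makes all the corresponding inequalities equalities. Therefore $\Psi=1$ almost everywhere, for every $k$. It follows that the law of $t_1$ given $t_0$ is $\nu_1$, that is, $\nu$ is a product measure.

Thus $\sigma^C_y$ is a product near $e$ for a set of $y$ of positive measure. By (b), ergodicity and Observation \ref{obs:rec}, it is almost surely a product on all of $T^C$. Properties (a) and (c) identify the factors.
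\end{proof}

\subsection{Invariance under commutators}

Fix a generic $y$, which we drop from the notation. Let $I^C$ be the closed group of those $t\in T^C$ such that $\sigma^Ct=\sigma^C$. It is equivariant under $A\times Z$, so its Lie algebra is graded. It is connected: by Observation \ref{obs:rec}, we can contract any of its elements into a ball that meets only the identity component.

For a ray $\chi$, let $\fr i^\chi$ be the Lie algebra of $I^\chi$. Let $\fr s^\chi$ be the Lie algebra generated by the weight components of the $\log t$, for $t\in\supp\sigma^\chi$. By (a), $I^\chi\subset\supp\sigma^\chi$. This defines spaces $\fr i_w\subset\fr s_w\subset\fr k_w$ for all $w\neq0$. The group $I^C$ is constant along the leaf by (a), so (c) shows that its Lie algebra is contained in $\bigoplus_{w\in C}\fr i_w$.

\begin{lemma}\label{lem:high}
For almost every $y$:
\begin{enumerate}
\item $[\fr s_v,\fr s_w]\subset\fr i_{v+w}$ if $v$ and $w$ are linearly independent;
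\item $\pi(\fr s_w)=\g_w$ for all $w\neq0$, and $\pi(\fr s_w\cap(\g\oplus\p))=\g_w$ if $w$ is a positive root;
\item $\fr i_w\cap\p=0$;
\item if $\mu$ is not $G$-invariant, then $\g_w\not\subset\fr i_w$ for some root $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\chi,\chi'$ be independent rays, $C$ the set of weights strictly between them, and $\fr i^C=\bigoplus_{w\in C}\fr i_w$. Proposition \ref{prop:product} gives
\[
\sigma^C*\sigma^\chi*\sigma^{\chi'}=c\,\sigma^C*\sigma^{\chi'}*\sigma^\chi
\]
for some $c>0$. So $\sigma^Ctt't^{-1}t'^{-1}=c\sigma^C$ for almost all $(t,t')$. By continuity, this holds on $\supp\sigma^\chi\times\supp\sigma^{\chi'}$, and $(e,e)$ gives $c=1$. Thus
\begin{equation}\label{eq:comm}
\log(tt't^{-1}t'^{-1})\in\fr i^C .
\end{equation}
Differentiating with respect to $t'\in I^{\chi'}$, we get $(\Ad t-1)\fr i^{\chi'}\subset\fr i^C$. This applies to all rays in the half-plane $\R\chi+\R_{>0}\chi'$. The sum of the corresponding $\fr i_w$ is therefore stable under $\ad\log t$, and under its weight components. This proves $[\fr s_v,\fr i_w]\subset\fr i_{v+w}$ for independent $v,w$.

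In particular, $\fr i^C$ is a subalgebra normalized by $\fr s^\chi$ and $\fr s^{\chi'}$. By \eqref{eq:comm}, $\log t$ and $\log t'$ commute modulo $\fr i^C$. So do their weight components, because $v+w$ determines $(v,w)\in\chi\times\chi'$. This proves (1).

(2) The graded subalgebra $\fr u=\pi(\fr s^\chi)$ of $\g^\chi$ is almost surely constant by ergodicity. Let $\zeta$ be the pull-back to $X$ of an increasing generating partition of $\Gamma\backslash G$ subordinate to the orbits of $\exp\fr u$, and let $\zeta_n=f^{-n}\zeta$. Since $\sigma^\chi$ projects into $\exp\fr u$, Observation \ref{obs:entropy} applies to $\eta=\eta^\chi\vee\zeta$. Expanding $H(f^{-1}\eta\vee\zeta_n|\eta)$ in two ways gives
\[
h^\chi=H(\zeta_n|\eta\vee\zeta_{n-1})+H(f^{-1}\eta|\eta\vee\zeta_n).
\]
The first term is at most $H(\zeta_1|\zeta)=\Tr(\ad a|_{\fr u})$. The second tends to $H(f^{-1}\eta^\chi|\eta^\chi\vee\mathcal F)$. By \eqref{eq:AR}, $\fr u=\g^\chi$.

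If $\chi$ contains a positive root, then $\mu$ is invariant under $\exp\g^\chi$, so $\bar yu\in X_1$ for almost every $u\in\exp\g^\chi$. By Lemma \ref{lem:leaves}(3) and (a), $\supp\sigma^\chi$ contains an element $(u,e^v)$ with $v\in\p$. We conclude by taking the weight components of its logarithm.

(3) If $v\in\fr i_w\cap\p$, there is $t$ such that $yt$ and $yte^v$ both lie in $Y_0$, above the same point of $X_1$. By uniqueness in Lemma \ref{lem:leaves}(2), $v=0$.

(4) If $\g^\chi\subset\fr i^\chi$ with positive probability, then this holds almost surely. The leafwise measures of $\mu$ along the orbits of $\exp\g^\chi$ are then Haar measures, so this group preserves $\mu$. These groups generate $G$.
\end{proof}

\subsection{A Lie algebra surjecting onto $\g$}

The next proposition is all that Section \ref{s:embedding} uses from the dynamics.

\begin{proposition}\label{prop:formal}
Assume that $\mu$ is not $G$-invariant. At almost every $y$, there is a Lie algebra $\fr h=\fr j+\fr b\subset\fr l$ of formal Killing fields, with a homomorphism $\pi:\fr h\to\g$, such that:
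\begin{enumerate}
\item $\fr j$ is an ideal, $\pi(\fr j)=\g$, and $\fr j\cap\p\cap\ker\pi$ has weight zero;
\item $\fr b=\lambda(\fr a)\ltimes\fr b_+$ is a subalgebra of $\p$, the weights of $\fr b_+$ are sums of simple roots, $\pi\circ\lambda=\mathrm{id}$ and $\pi(\fr b_+)=\fr n$;
\item every weight of $\fr b\cap\ker\pi$ is a positive multiple of a simple root.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work in $\fr k$. For $w\neq0$, let $\fr j_w\subset\fr i_w$ be the sum of the $[\fr s_{w_1},\fr s_{w_2}]$, with $w_1,w_2$ independent and $w_1+w_2=w$. Let $\fr j_0=\sum_w[\fr s_{-w},\fr j_w]$ and $\fr j=\bigoplus\fr j_w$. We claim that every $\fr s_v$ normalizes $\fr j$.

If $v,w$ are independent, then $[\fr s_v,\fr j_w]\subset\fr j_{v+w}$ by definition. If $v,w$ are proportional and non-zero, then $v$ is independent of each $w_i$, and the Jacobi identity gives
\[
[\fr s_v,[\fr s_{w_1},\fr s_{w_2}]]\subset[\fr j_{v+w_1},\fr s_{w_2}]+[\fr s_{w_1},\fr j_{v+w_2}].
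\]
When $v+w\neq0$, the pairs of weights on the right are independent, so the right side lies in $\fr j_{v+w}$. The case $v+w=0$ shows that $\fr j_0$ is already spanned by the $[\fr s_{-w},\fr j_w]$ with $w$ outside any prescribed line. Prescribing $\R v$ and using the Jacobi identity again gives $[\fr s_v,\fr j_0]\subset\fr j_v$. This proves the claim.

So $\fr j$ is an ideal of the Lie algebra generated by the $\fr s_v$. By Lemma \ref{lem:high}(2), $\pi(\fr j)$ is an ideal of $\g$. It is non-zero because the root spaces of two adjacent simple roots do not commute. Hence $\pi(\fr j)=\g$.

Let $\fr b_+$ be generated by the $\fr s_\alpha\cap(\g\oplus\p)$, for $\alpha$ simple. Let $\fr b$ be its sum with the graph of $\lambda$, and $\fr h=\fr j+\fr b$. If $w\neq0$ is not a multiple of a simple root, then $\fr b_w\subset\fr j_w$, so $\fr b_w\cap\ker\pi=0$ by Lemma \ref{lem:high}(3). The same lemma gives the last assertion of (1).

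Finally, $\fr h\cap\g$ is an ideal of $\g$. If it were $\g$, then $\g=[\g,\fr j]\subset\fr j$, contradicting Lemma \ref{lem:high}(4). So $\fr h$ projects injectively into $\fr l$, and we identify it with its image.
\end{proof}

\begin{remark}\label{rem:canonical}
As a subalgebra of $\fr k$, the ideal $\fr j$ depends measurably and $(A\times Z)$-equivariantly on $y$. It is normalized by $\supp\sigma^C$ for every cone $C$. Indeed, by Proposition \ref{prop:product}, this support is a product of the sets $\supp\sigma^\chi\subset\exp\fr s^\chi$.
\end{remark}

\section{Proof of the embedding theorems}\label{s:embedding}

We keep the notation of Proposition \ref{prop:formal}. The bracket of $\fr h$ is the commutator of $\fr l\subset\fr{gl}(\mathbf V)$ minus $\kappa$. The two brackets agree when one argument is in $\p$.

\subsection{Levi factors}

Choose a Levi subalgebra of $\fr h$ stable under the commuting diagonalizable derivations $\ad\lambda(\fr a)$. Exactly one of its simple ideals is mapped isomorphically onto $\g$. Let $\iota:\g\to\fr h$ be the inverse map. Then $\iota(\g)\subset\fr j$, because $\fr h/\fr j$ is solvable, and $z(a)=\lambda(a)-\iota(a)$ lies in the centralizer $\fr c$ of $\iota(\g)$.

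Put $\fr u=[\iota(\g),\rad\fr h]$, so that $\fr h=\iota(\g)\oplus\fr u\oplus\fr c$. The subalgebra $\fr r$ generated by $\fr u$ is a nilpotent ideal of $\fr h$, contained in $\fr j\cap\ker\pi$. Decompose $\fr u$ into non-trivial irreducible $\g$-modules $U_i$ on which $z$ acts by a character $\delta_i\in\fr a^*$. We call the $U_i$ the \emph{factors}. Let $\varpi_i$ be the highest weight of $U_i$, and $\tau_i=\varpi_i+\delta_i$. We say that $U_i$ is \emph{free} if $\tau_i\neq0$, and \emph{obstructing} if $\tau_i$ is a positive multiple of a simple root.

For a $\g$-module $U$, let $U(\delta)$ be the $\fr b$-module obtained through $\pi$ and twisted by $\delta\in\fr a^*$. The ideal $\fr r$ acts trivially on the composition factors of the $\fr h$-module $\fr r$. On them, $\xi\in\fr b_w$ acts as $\iota(\pi\xi)$ plus an element of $\fr c$ that shifts $z$-weights by $w$. Filtering by $z$-weights, we get a filtration of the $\fr b$-module $\fr r$. Its quotients are the $U_i(\delta_i)$ and some characters, which are non-empty sums of the $\delta_i$.

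\begin{observation}\label{obs:weights}
The weights of $\fr l/\p$, counted with multiplicity, contain the disjoint union of those of the free $U_i(\delta_i)$ and of those of $\g/\pi((\iota(\g)\oplus\fr r)\cap\p)$.
\end{observation}

\begin{proof}
The $\fr b$-module $\fr r\cap\p$ has weight zero, whereas a non-zero submodule of $U_i(\delta_i)$ has the weight $\tau_i$. So the free factors survive in $\fr r/(\fr r\cap\p)$.
\end{proof}

\begin{lemma}\label{lem:levi}
If no factor is obstructing, $\iota$ can be chosen such that $\fr b$ normalizes $\iota(\g)$.
\end{lemma}

\begin{proof}
We first show that $H^1(\fr b_+,U_i(\delta_i))$ has no class of weight zero. A cocycle of weight zero restricts to a $\fr b$-equivariant map on $\fr b\cap\ker\pi$. If this map were non-zero, $\tau_i$ would be a weight of $\fr b\cap\ker\pi$, and $U_i$ would be obstructing. So the cocycle descends to $\fr n$. By Kostant's theorem \cite{Ko}, applied to the complexified minimal parabolic subalgebra, the weights of $H^1(\fr n,U_i)$ have the form $\varpi_i-m\alpha$, with $\alpha$ simple and $m\geq1$. None of them equals $-\delta_i$, so the cocycle is a coboundary.

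Let $(\fr r^k)$ be the lower central series of $\fr r$, and assume inductively that $\fr b$ normalizes $\iota(\g)\oplus\fr r^k$. Let $E$ be the sum of the non-trivial isotypic components of the $\g$-module $\fr r^k/\fr r^{k+1}$. For $\xi\in\fr b_+$, Whitehead's lemma gives a unique $c(\xi)\in E$ such that $\xi-c(\xi)$ normalizes $\iota(\g)$ modulo $\fr r^{k+1}$. The map $c$ is a cocycle of weight zero. Since $E$ is filtered by some of the $U_i(\delta_i)$, it is a coboundary. After conjugating $\iota$ by the exponential of an element of $\fr r^k$ of weight zero, $\fr b$ normalizes $\iota(\g)\oplus\fr r^{k+1}$.
\end{proof}

\subsection{Removing the curvature}

\begin{lemma}\label{lem:trace}
Assume that one of the following holds:
\begin{enumerate}
\item $\fr b$ normalizes $\fr d=\iota(\g)$;
\item there is an obstructing factor, it is the only free factor, and $\fr d=\iota(\g)\oplus\fr r$.
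\end{enumerate}
Assume also that $\pi(\fr d\cap\p)\neq0$. Let $\cA\subset\mathrm{End}(\mathbf V)$ be the unital associative algebra generated by $\fr d$. Then $\fr d\cap\ker\pi\subset\rad\cA$, and $\iota$ induces an injective Lie algebra homomorphism $\g\to\cA/\rad\cA$.
\end{lemma}

\begin{proof}
We claim that every $\fr b$-invariant multilinear form on $\fr d$ is the pull-back of a $\g$-invariant form on $\g$. In case (1), this holds because a vector of a finite-dimensional $\g$-module that is killed by $\fr a\oplus\fr n$ is invariant.

In case (2), let $\tau_1$ be a multiple of the simple root $\alpha$. Choose $a_0\neq0$ in the closed positive chamber with $\alpha(a_0)=0$. For all $i$, we have $\tau_i(a_0)=0$, hence $\delta_i(a_0)=-\varpi_i(a_0)<0$. The space of $k$-linear forms on $\fr d$, modulo the pull-backs, is filtered by modules $U(-\delta)$ where $\delta$ is a non-empty sum of the $\delta_i$. A $\fr b$-invariant vector of $U(-\delta)$ would be a highest weight vector of weight $\delta$. This is impossible since $\delta(a_0)<0$, and the claim follows. Note also that the weights of $\fr r$ are non-positive on $a_0$. So in both cases, if $\theta$ is the highest root, $\fr d_\theta=\iota(\g_\theta)$.

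Now consider the $\fr b$-invariant forms
\[
\Tr(\xi_1\xi_2\cdots\xi_k)\qquad\text{and}\qquad\Tr(\kappa(\xi_1,\xi_2)\xi_3\cdots\xi_k).
\]
Recall that $\rad\cA$ is the kernel of the trace form of $\cA$. By the claim, the first forms vanish for $\xi_1\in\ker\pi$, so $\fr d\cap\ker\pi\subset\rad\cA$. The second ones descend to invariant forms on $\g$. Their kernel in the first variable is an ideal containing $\pi(\fr d\cap\p)$, so they vanish. Hence $\kappa(\xi_1,\xi_2)$, which belongs to $\cA$, lies in $\rad\cA$. Thus $\iota$ is a homomorphism modulo $\rad\cA$.

The space $\pi(\fr d\cap\p)$ is stable under $\fr a\oplus\fr n$, so it meets $\g_\theta$. We get a non-zero $\xi\in\iota(\g_\theta)\cap\p$, and an $\fr{sl}_2$-triple gives $\xi'\in\iota(\g)$ with $[[\xi,\xi'],\xi]=2\xi$. As $\xi\in\p$, this identity also holds for commutators. If $\iota(\g)$ were in $\rad\cA$, then $\xi$ would lie in all the powers of this nilpotent ideal, which is absurd. So the homomorphism is non-zero, hence injective.
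\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Take $M'=M$. If $\mu$ is $G$-invariant, Observation \ref{obs:measure} suffices. If there is a free factor, it is a non-trivial $\g$-module of dimension at most $d$ by Observation \ref{obs:weights}. Otherwise, apply Lemma \ref{lem:levi}. If $\iota(\g)\cap\p=0$, the adjoint module has dimension at most $d$. If not, Lemma \ref{lem:trace} gives a non-trivial action of $\g$ on a composition factor of the $\cA$-module $\R^{d+1}$. In the affine case $\cA$ preserves a hyperplane, so this factor has dimension at most $d$.
\end{proof}

\subsection{Counting isotropic directions}

From now on the geometry is conformal, of signature $(p,q)$ with $p\leq q$. The algebra $\lambda(\fr a)$ acts conformally on $\fr l/\p\simeq\R^{p,q}$. So there is $w_0\in\fr a^*$ such that the weight spaces of $w$ and $w'$ are orthogonal unless $w+w'=2w_0$. Writing $m(w)$ for the multiplicity of $w_0+w$, we get
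\begin{equation}\label{eq:count}
p\geq\sum_{\{w,-w\},\ w\neq0}\max(m(w),m(-w)).
\end{equation}

\begin{lemma}\label{lem:count}
Let $U_1,U_2$ be non-trivial irreducible $\g$-modules and $\fr q$ a standard maximal parabolic subalgebra. Assume that the weights of $\fr l/\p$ contain those of
\[
\mathrm{(i)}\ \ U_1(\delta_1)\oplus U_2(\delta_2)\oplus\g/\fr q,\qquad\text{or of}\qquad\mathrm{(ii)}\ \ U_1(\delta_1)\oplus\g .
\]
Then $\g$ embeds into $\so(p,q)$.
\end{lemma}

\begin{proof}
In case (ii), put $U_2=\g$. Let $o$ be the smallest size of a non-zero orbit of the Weyl group. It equals $r+1$ in type $A_r$, $2r$ in the other classical types of rank $r$, and $6,24,27,56,240$ in types $G_2,F_4,E_6,E_7,E_8$.

Let $u$ be a highest weight vector of a non-trivial irreducible module, of weight $\varpi$. If $\langle\varpi,\alpha\rangle>0$, then $\xi\mapsto\xi u$ is injective on $\g_{-\alpha}$ by $\fr{sl}_2$-theory. So $\varpi-\alpha$ has multiplicity at least $\dim\g_\alpha$. Every Weyl orbit of roots contains such an $\alpha$ different from $\varpi$, unless it contains $\varpi$ and consists of mutually orthogonal pairs. With the standard tables of root multiplicities, this gives a number $m$, listed below, such that each $U_i$ has at least $o$ non-zero weights of multiplicity at least $m$. Deleting the weight $w_0$, we obtain
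\begin{equation}\label{eq:bounds}
p\geq m(o-1),\qquad q\geq\min(\dim U_1,\dim U_2).
\end{equation}
We now go through the classification.

\smallskip
\emph{$\g$ is split, complex, or $\fr{sl}(k,\mathbf H)$.} All roots have multiplicity $m=1,2,4$ respectively. The smallest non-trivial module, added to its dual if it is not orthogonal, embeds $\g$ into $\so(mo,mo)$. Counting each summand separately, there remain at least $2o-1$ weights of multiplicity at least $m$ outside $w_0$. Indeed, $\g/\fr q$ has at least two weights, and $\g$ has at least $o+1$. So $p\geq mo$ by \eqref{eq:count}.

\smallskip
\emph{$\g$ is in the following table.} The last line is the signature of an orthogonal module, and \eqref{eq:bounds} suffices. The algebras $\fr{su}(2,2)$ and $\so^*(8)$ belong to the first column.
{\small\[
\begin{array}{|c|c|c|c|c|c|c|c|}\hline
\g&\so(r,k)&\fr{su}(r,k)&\fr{sp}(r,k)&\so^*(2k)&\fr e_{6(2)}&\fr e_{7(-5)}&\fr e_{8(-24)}\\\hline
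o&2r&2r&2r&2\lfloor k/2\rfloor&24&24&24\\\hline
m&1&2&3&4&2&4&8\\\hline
&(r,k)&(2r,2k)&(4r,4k)&(2k,2k)&(38,40)&(64,69)&(112,136)\\\hline
\end{array}
\]}

\emph{$\g=\fr e_{6(-14)}\subset\so(22,32)$.} Here $o=4$, $m=6$, $\dim\g/\fr q\geq21$ and $\dim U_i\geq54$. We get $2p\geq18+18+13$ in case (i) and $2p\geq18+60$ in case (ii), with $q\geq54$.

\smallskip
\emph{$\g=\fr e_{7(-25)}\subset\so(56,56)$.} Here $o=6$, $m=8$, $\dim\g/\fr q\geq27$ and $\dim U_i\geq56$. Deleting the zero weight of $U_i$ leaves dimension at least $48$. Deleting a non-zero weight leaves at least $\frac56\dim U_i>46$. So $2p\geq47+47+19$ in case (i), and $2p\geq47+102$ in case (ii).

\smallskip
\emph{$\g=\fr e_{6(-26)}\subset\so(27,27)$.} The root system is $A_2$ and $m=8$. Suppose that some $U_i$ has dimension greater than $27$, hence at least $78$. Deleting a non-zero weight leaves dimension at least $52$. If $0$ is a weight, the six roots have multiplicity at least $8$ in $U_i$, since multiplicities of dominant weights do not increase along the dominance order. Thus $2p\geq48+19$.

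There remains case (i) with $\dim U_1=\dim U_2=27$. The weights of $U_i$ are the vertices of a triangle, with multiplicity $1$, and the midpoints of its sides, with multiplicity $8$. The module $\g/\fr q$ has two weights of multiplicity $8$, which differ by a root. Unless $w_0$ has multiplicity $8$ in all three summands, $2p\geq70-17$, so $p\geq27$. If it does, take $w_0$ as origin. The five other weights of multiplicity $8$ lie at roots, and contribute at least $24$ to \eqref{eq:count}. Each triangle has two vertices at opposite roots, which add $2$ in total. The last two vertices are not at roots and add at least $1$. Again $p\geq27$.
\end{proof}

\subsection{Conformal actions}

\begin{proposition}\label{prop:hyp}
If $\g$ does not embed into $\so(p,q)$, then $\mu$ is not $G$-invariant, and the hypotheses of Lemma \ref{lem:trace} hold at almost every $y$ for a suitable $\iota$.
\end{proposition}

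\begin{proof}
Since $\p\simeq\fr{co}(p,q)\ltimes\R^{p+q}$, the algebra $\g$ does not embed into $\p$. So $\mu$ is not $G$-invariant. Moreover, $\pi(\fr h\cap\p)$ is a proper subalgebra of $\g$. As it contains $\fr a\oplus\fr n$, it lies in a standard maximal parabolic subalgebra.

Suppose that some factor is obstructing. By Observation \ref{obs:weights} and Lemma \ref{lem:count}, it is the only free factor, and $\pi((\iota(\g)\oplus\fr r)\cap\p)\neq0$. This is case (2) of Lemma \ref{lem:trace}.

Otherwise, take $\iota$ as in Lemma \ref{lem:levi}, and suppose that $\iota(\g)\cap\p=0$. Then $\g$ is a $\fr b$-submodule of $\fr l/\p$, and the metric restricts to a quadratic form $Q$ on $\g$. This form is zero or a highest weight vector of $S^2\g^*$. If $Q$ is non-zero of weight $0$, it is invariant and non-degenerate, so $\g\subset\so(\g,Q)\subset\so(p,q)$. In the other cases, $\g_0\oplus\fr n$ is isotropic. Its dimension bounds both indices of the Killing form, so $\g\subset\so(p,p)$. Both conclusions are excluded, and we are in case (1) of Lemma \ref{lem:trace}.
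\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
We may assume that $\g$ does not embed into $\so(p,q)$, and apply Lemma \ref{lem:trace}. Let $V_1\subset\mathbf V$ be a maximal totally isotropic $\cA$-submodule. Every submodule of $V_1^\perp/V_1$ is non-degenerate, so this quotient is semi-simple. Let $V_1'$ be the sum of the composition factors of $V_1$. Then
\begin{equation}\label{eq:ss}
V_1'\oplus(V_1')^*\oplus V_1^\perp/V_1
\end{equation}
is the sum of the composition factors of $\mathbf V$, and carries a natural form of signature $(p+1,q+1)$. By Lemma \ref{lem:trace}, $\g$ acts on it faithfully, by skew-symmetric maps.
\end{proof}

\section{Conformal flatness in optimal index}\label{s:flat}

We now prove Theorem \ref{thm:flat}. Suppose that $M$ is not conformally flat, and take for $M'$ the closure of $\{\kappa\neq0\}$. We will show that $\kappa$ vanishes near almost every $y$, which is a contradiction. The reduction to a local statement is as in \cite{Pe1,Pe2}, and the control of nearby points follows Frances' notion of stable holonomy sequences \cite{Fr}.

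\subsection{The representation at a generic frame}

\begin{lemma}\label{lem:rho}
For almost every $y$, the map $\iota$ is a representation $\rho_y:\g\to\so(\mathbf V)$ with compact centralizer, which fixes no non-zero isotropic vector. We have $\rho_y|_{\fr a}=\lambda$ and $\rho_y(\fr n)\subset\p$, and the weights of $\fr l/\p$ are non-positive on the positive chamber. Finally, $\rho_y(\g)$ is the smallest ideal of $\fr j$ mapped onto $\g$.
\end{lemma}

\begin{proof}
In \eqref{eq:ss}, $\g$ acts trivially on $V_1'$, whose dimension is at most $p+1$. Since $\g$ does not embed into $\so(p,q)$, we get $V_1=0$. So $\mathbf V$ is semi-simple and $\rad\cA=0$. Hence we are in case (1) of Lemma \ref{lem:trace}, and $\rho=\iota$ is a representation.

Its centralizer is reductive. It contains no non-zero $\R$-split element, as such an element would have an isotropic eigenspace. So it is compact. For $\xi\in\fr b$, the element $\xi-\rho(\pi\xi)$ centralizes $\rho(\g)$. For $\xi\in\lambda(\fr a)$ it is $\R$-split, hence zero. The centralizer therefore has weight zero, and $\xi=\rho(\pi\xi)$ on $\fr b_+$ as well.

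Let $V\subset\mathbf V$ be a non-trivial irreducible submodule, of highest weight $\varpi$. It is non-degenerate. Its orthogonal is definite, because $\g$ does not embed into $\so(p,q)$, and so it is the space of fixed vectors. The isotropic line stabilized by $\p$ is stable under $\rho(\fr a\oplus\fr n)$, so it lies in $V_\varpi$. Thus the weights of $\fr l/\p$ have the form $w-\varpi$, with $w$ a weight of $\mathbf V$.

All the $\delta_i$ vanish. A factor $U_i$ would thus be free, and $\varpi_i$ would be a weight of $\fr l/\p$, which is impossible. So $\fr r=0$ and $\rho(\g)$ is an ideal. An ideal of $\fr j$ mapped onto $\g$ does not commute with $\rho(\g)$, hence contains it.
\end{proof}

Fix $a$ in the open positive chamber. We also write $\rho_y$ for the homomorphism from $G$ to $L=\mathrm{PO}(p+1,q+1)$.

\begin{lemma}\label{lem:bounded}
For almost every $y$ and almost every $u\in N$, the sequence $y\,(u,\rho_y(u))\,\tilde a^{-n}$, $n\geq0$, has a convergent subsequence in $Y$.
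\end{lemma}

\begin{proof}
By Remark \ref{rem:canonical} and Lemma \ref{lem:rho}, the graph of $\rho_y$ depends measurably and equivariantly on $y$. Apply Observation \ref{obs:rec} to $-a$. Then
\[
\rho_{yh_j}=\Ad(z_j^{-1}e^{-n_j\lambda(a)})\circ\rho_y\longrightarrow\rho_y .
\]
The $P$-orbit of $\rho_y$ is locally closed and its stabilizer is compact. So $z_j^{-1}e^{-n_j\lambda(a)}$ is bounded, and so is $y\tilde a^{-n_j}$. We may assume that this holds for every frame of $Y_0$ above $X_1$.

As $\mu$ is $N$-invariant, $\bar yu\in X_1$ for almost every $u\in N$. Let $C$ be the cone spanned by the positive roots. By Lemma \ref{lem:leaves}(3), $y(u,e^v)\in Y_0$ for some $v\in\p^C$, and $(u,e^v)\in\supp\sigma_y^C$. By Remark \ref{rem:canonical}, this element normalizes $\fr j$, hence the graph of $\rho_y$. So $\rho_y(u)^{-1}e^v$ lies both in the compact centralizer of $\rho_y$ and in the unipotent group $\exp\p^C$. Thus $e^v=\rho_y(u)$, and the first paragraph applies to $y(u,\rho_y(u))$.
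\end{proof}

\subsection{Vanishing of the curvature near a generic frame}

Fix such a $y$ and write $\rho=\rho_y$. There is a set $N'\subset N$ of positive measure, as close to $e$ as we wish, for which the subsequences $(n_j)$ of Lemma \ref{lem:bounded} stay in one compact subset of $Y$. Let $L_-<L$ be the connected subgroup with Lie algebra $\fr l_-=\bigoplus_{w(a)\leq0}\fr l_w$. By Lemma \ref{lem:rho}, $\fr l=\fr l_-+\p$. So, for all small $\xi\in\fr l$ and all $u\in N'$, we can write
\[
e^{s\xi}=\rho(u)k(s)\rho(u)^{-1}\phi(s),\qquad 0\leq s\leq1,
\]
where $k(s)\in L_-$ and $\phi(s)\in P$ are uniformly short paths starting at $e$. The path
\[
y(s)=\exp_y(s\xi)\,(u,\phi(s)^{-1}\rho(u))
\]
starts at $y(u,\rho(u))$ and has velocity $k^{-1}\dot k\in\fr l_-$ in the parallelism. Translation by $\tilde a^{-n}$ does not expand $\fr l_-$. Hence $y(1)\tilde a^{-n_j}$ is bounded, provided $\xi$ lies in a neighborhood of $0$ that does not depend on $u$.

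Consider $\kappa'=e^\xi\cdot\kappa(\exp_y\xi)$ in the $L$-module $\Lambda^2\fr l^*\otimes\fr l$. By equivariance of $\kappa$,
\[
e^{n_j\lambda(a)}\rho(u)^{-1}\cdot\kappa'=\big(e^{n_j\lambda(a)}k(1)e^{-n_j\lambda(a)}\big)\cdot\kappa\big(y(1)\tilde a^{-n_j}\big),
\]
and the right side is bounded. So $\rho(u)^{-1}\kappa'$ has no component of weight $w$ with $w(a)>0$. Since $N'$ is Zariski dense, this is true for all $u\in N$. But in a non-trivial irreducible $G$-module, the span of any non-zero $N$-orbit contains a highest weight vector, whose weight is positive on $a$. Consequently $\kappa'$ is $\rho(G)$-invariant.

Identify $\fr l^*$ with $\Lambda^2\mathbf V$. Let $v_0$ span the line stabilized by $\p$, and let $v=e^\xi v_0$. Since $\kappa$ vanishes on $\p$, we have $\kappa'\in\Lambda^2(v\wedge\mathbf V)\otimes\fr l$. By invariance, the same holds with $v$ replaced by any vector of its $G$-orbit. As $v$ is isotropic, it is not fixed, so this orbit spans a space of dimension at least $3$. A bivector divisible by three independent vectors is zero. Hence $\kappa'=0$.

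Thus $\kappa(\exp_y\xi)=0$ for all small $\xi\in\fr l$. A point of $M'$ has a conformally flat neighborhood, contrary to the definition of $M'$. This proves Theorem \ref{thm:flat}.\qed

\end{document}
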